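\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\A}{\mathcal A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{Special Lagrangian Spheres in Calabi-Yau Threefolds: \\
Chern-Simons flux and uniform gluing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a compact Calabi-Yau threefold, with one fixed metric of holonomy $\mathrm{SU}(3)$, can contain infinitely many immersed special Lagrangian $3$-spheres. For an open set of double octics, the number of such spheres grows at least exponentially with the volume, and their phases are dense in an interval. On explicit quintic threefolds we obtain exponentially many special Lagrangian rational homology spheres.

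These results come from a gluing theorem for connected sums along trees, whose constants do not depend on the tree. The uniformity is obtained by prescribing the value of a Chern-Simons type functional on every neck.
\end{abstract}

\section{Introduction} \label{introsec}

Special Lagrangian spheres in a Calabi-Yau threefold give rise to BPS hypermultiplets in string theory, and they are the expected mirrors of stable spherical sheaves. Like all special Lagrangian rational homology spheres they are rigid, and Joyce~\cite{Jcount} has proposed an invariant which counts such submanifolds. The conjectures of Thomas-Yau and Joyce~\cite{TY, Jconj} suggest that they are abundant. Acharya, Braun, Svanes and Valandro~\cite{ABSV} conjecture that the Schoen threefold contains infinitely many special Lagrangian spheres. The description of branes by quivers~\cite{De} predicts that, across certain walls in the moduli space, the number of stable branes grows exponentially~\cite{GLMMN} and their phases become dense in an arc~\cite{DHKK}.

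We consider the basic existence problem behind these predictions. {\em Can a compact threefold, with a fixed Ricci-flat metric of holonomy $\mathrm{SU}(3)$, contain infinitely many special Lagrangian spheres?} Individual spheres are known to arise as components of real loci, as vanishing cycles near a conifold (Hein and Sun~\cite{HS}), and in collapsing K3 fibrations (Chiu and Lin~\cite{CL}). The work closest to ours is the construction of connected sums by Butscher~\cite{Bu}, Y.-I.~Lee~\cite{YL}, D.~Lee~\cite{DL} and especially Joyce~\cite[\S 9]{JV}, who allows several necks and a varying complex structure. In these gluing results a parameter must be small, and how small depends on the submanifold being built. So they yield only finitely many examples for any one metric. As far as we know, no threefold with holonomy $\mathrm{SU}(3)$ was known to contain infinitely many special Lagrangian rational homology spheres with distinct images, whether embedded or immersed.

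We answer the question affirmatively for immersed spheres. We do not prove that our spheres are embedded, and our examples do not include the Schoen threefold. The contents of the sections are as follows.

Section~\ref{reviewsec} collects standard facts about special Lagrangians and Lawlor necks, and fixes notation.

In Section~\ref{fluxsec} we define a functional resembling that of Karigiannis and Leung~\cite{KL}. They study calibrated cycles in $\mathrm G_2$-manifolds through Chern-Simons functionals and Abel-Jacobi maps, which integrate the parallel forms over {\em bounding chains}. We apply our functional to the waist of a neck, and call its value the {\em flux}. Proposition~\ref{neckprop} inserts a neck between two sheets, and shows that the errors created on the sheets integrate exactly to plus and minus the flux.

Section~\ref{gluingsec} contains the gluing result, Theorem~\ref{gluingthm}. Given an acyclic configuration of special Lagrangians of equal phase, there is a {\em single} neighbourhood of the Calabi-Yau structure in which {\em every} stable tree of copies of them is realized by a special Lagrangian connected sum. The number of summands and the ratios between the sizes of the necks are unrestricted. The fluxes are dictated by the periods, and for this reason errors do not accumulate along the tree.

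Our main results are in Section~\ref{examplessec}. By Theorem~\ref{octicthm}, every member of a non-empty open set of double octics contains at least $e^{cV}$ immersed special Lagrangian $3$-spheres of volume at most $V$, for some $c>0$ and all large $V$, and their phases are dense in an interval. Theorem~\ref{quinticthm} gives the same growth for rational homology spheres in the quintic $x_1^5 + \cdots + x_5^5 + s x_1^3 x_2^2 = 0$, for all small $s \neq 0$.

Section~\ref{conclusionsec} records an extension and some open questions.

\section{Review of special Lagrangian geometry} \label{reviewsec}

General references for this section are~\cite{HL} and~\cite{JV}. A {\em Calabi-Yau structure} $(J, \omega, \Omega)$ on a compact $6$-manifold $X$ consists of a complex structure, a Ricci-flat K\"ahler form, and a holomorphic volume form, which equals $dz_1 \wedge dz_2 \wedge dz_3$ in a unitary frame at each point. An immersed $3$-manifold $L$ is {\em special Lagrangian of phase $\theta$} if $\omega$ and $\im(e^{-i\theta} \Omega)$ pull back to zero. We orient it by $\re(e^{-i\theta}\Omega)$. If $L$ is closed, its period is
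\begin{equation*}
Z(L) = \int_L \Omega = e^{i\theta} \, \mathrm{Vol}(L).
\end{equation*}
Special Lagrangians are minimal, so those of class $C^{1,\gamma}$ are real analytic. By McLean~\cite{M} their infinitesimal deformations are the harmonic $1$-forms. In particular rational homology spheres are rigid.

In a polarized family of Calabi-Yau threefolds, the metrics given by Yau's theorem depend smoothly on the parameters. By Moser's theorem we may therefore regard nearby members as structures $(J, \omega, \Omega)$ on one manifold, with $\omega$ fixed and $\Omega$ varying smoothly. Normalizing $\Omega$ multiplies all periods by the same positive number, which will never matter.

Let $L$ be a closed, connected, embedded special Lagrangian of phase $0$ for $(J_0, \omega, \Omega_0)$. Identify a neighbourhood of $L$ symplectically with a neighbourhood of the zero section of $T^*L$. For a closed real $3$-form $\Theta$ and a small function $u$ on $L$, put
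\begin{equation*}
F_\Theta(u) = (du)^* \Theta.
\end{equation*}
This is a $3$-form on $L$, and $\int_L F_\Theta(u) = \int_L \Theta$ by Stokes' theorem. For $\Theta = \im \Omega_0$ its linearization at $u = 0$ is, up to sign, the Laplacian times the volume form~\cite{M}.

\begin{lemma} \label{sheetlemma}
There are $\epsilon_0, C > 0$ with the following property. Let $\Theta$ be closed and let $\sigma$ be a $3$-form on $L$, with
\begin{equation*}
\int_L \sigma = \int_L \Theta, \qquad
\epsilon = \| \Theta - \im \Omega_0 \|_{C^{10}} + \| \sigma \|_{C^{0,\gamma}} \leq \epsilon_0.
\end{equation*}
Then $F_\Theta(u) = \sigma$ has a solution with $\| u \|_{C^{2,\gamma}} \leq C \epsilon$. For fixed $\Theta$, the map $\sigma \mapsto u$ is continuous on this set of forms, from the $C^0$ to the $C^2$ topology.
\end{lemma}
\begin{proof}
Apply the implicit function theorem to $F_\Theta(u) - \sigma$, for $u$ of mean zero, modulo constant multiples of the volume form. The remaining constant vanishes, because $F_\Theta(u)$ and $\sigma$ have the same integral. The solution is unique in a fixed ball of $C^{2,\gamma}$, so continuity follows from the Arzel\`a-Ascoli theorem.
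\end{proof}

\begin{defn} \label{typedefn}
Let $L^+$ and $L^-$ be special Lagrangians of phase $0$. A point $x \in L^+ \cap L^-$ is of {\em type one from $L^+$ to $L^-$} if there are an orthonormal basis $e_1, e_2, e_3$ of $T_x L^+$ and angles $\phi_j > 0$, with $\phi_1 + \phi_2 + \phi_3 = \pi$, such that the vectors $e^{i\phi_j} e_j$ span $T_x L^-$.
\end{defn}

Such intersections are transverse. They all have the same sign, since these pairs of planes form a connected set. The model is $\C^3$ with $\Omega_c = dz_1 \wedge dz_2 \wedge dz_3$ and
\begin{equation*}
\Pi^+ = \R^3, \qquad \Pi^- = e^{i\phi_1} \R \oplus e^{i\phi_2} \R \oplus e^{i\phi_3} \R.
\end{equation*}
Choose linear coordinates $(q,p) \in \R^3 \times \R^3$ with $\omega = \sum dq_j \wedge dp_j$, $\Pi^+ = \{ p = 0 \}$ and $\Pi^- = \{ q = 0 \}$. Near $\Pi^+$ we write $(x,y) = (q,p)$, and near $\Pi^-$ we write $(x,y) = (p,-q)$. In both cases $(x,y)$ are cotangent coordinates over the plane.

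\begin{thm}[Lawlor~\cite{La}; see also~{\cite[\S 6]{JV}}] \label{lawlorthm}
For $a_1, a_2, a_3 > 0$ put
\begin{gather*}
P(s) = \frac{\prod_j (1 + a_j s^2) - 1}{s^2}, \qquad
\psi_j(s) = \int_{-\infty}^s \frac{a_j \, ds'}{(1 + a_j s'^2) \sqrt{P(s')}}, \\
z_j(s) = e^{i \psi_j(s)} (a_j^{-1} + s^2)^{1/2}.
\end{gather*}
The $a_j$ can be chosen in $(0,1]$ so that $\psi_j(\infty) = \phi_j$. Then
\begin{equation*}
N = \{ (z_1(s) \xi_1, z_2(s) \xi_2, z_3(s) \xi_3) : s \in \R, \ \xi \in S^2 \}
\end{equation*}
is an embedded special Lagrangian of phase $0$. Outside a compact set it consists of two graphs $y = df^\pm(x)$ over $\Pi^\pm$, with $\nabla^k f^\pm = O(|x|^{-1-k})$ for all $k \geq 0$.
\end{thm}

The sphere $S = \{ s = 0 \}$ is the {\em waist} of $N$. It divides $N$ into halves $N^\pm$ asymptotic to $\Pi^\pm$, and we orient it as the boundary of $N^-$.

Throughout, $\gamma \in (0,1)$ is fixed. We write $\Theta_c = \im \Omega_c$, and $\rho$ for the Euclidean distance to the origin of $\C^3$, so that $\rho \geq 1$ on $N$. The letter $C$ denotes constants that may change from line to line. They never depend on the size of a neck or on a tree.

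\section{The Chern-Simons flux of a neck} \label{fluxsec}

\subsection{The flux functional}

Let $D = \{ |q| \leq 6, \ |p| \leq 6 \}$, and let $\Theta$ be a closed $3$-form on $D$.

\begin{defn} \label{fluxdefn}
The {\em flux} of a $2$-cycle $\Sigma$ in $D$ is
\begin{equation*}
\A_\Theta(\Sigma) = \int_B \Theta,
\end{equation*}
where $B$ is any $3$-chain in $D$ with $\partial B = \Sigma$. It does not depend on $B$, since $D$ is contractible.
\end{defn}

\begin{rmk}
Let $\Theta = \im(e^{-i\theta} \Omega)$, and let $\tau$ be the coordinate on a circle of length one. The $4$-form of the product $\mathrm G_2$-structure on $S^1 \times X$ is $\frac12 \omega^2 - d\tau \wedge \Theta$, and its integral over $S^1 \times B$ is $-\A_\Theta(\Sigma)$. Thus, up to sign, the flux is the Chern-Simons functional of~\cite[\S 5.2]{KL} evaluated on $S^1 \times \Sigma$. It takes the same value on any two cross-sections of a special Lagrangian neck.
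\end{rmk}

\begin{lemma} \label{modelfluxlemma}
The flux $\A_0 = \A_{\Theta_c}(S)$ of the Lawlor neck is positive.
\end{lemma}
\begin{proof}
We have $\psi_j(0) = \phi_j/2$. So $S$ bounds the image of the unit ball of $\R^3$ under $\xi_j \mapsto e^{i\phi_j/2} a_j^{-1/2} \xi_j$. The ball has its standard orientation, because $N^+$ is oriented like the exterior of a ball in $\R^3$. As $\sum \phi_j = \pi$, we obtain $\A_0 = \frac{4\pi}{3} (a_1 a_2 a_3)^{-1/2}$.
\end{proof}

\subsection{Necks between perturbed sheets}

For small $t > 0$, let $N_t$ be the compact part of $tN$ obtained by cutting both ends at $|x| = 5$. We call the two regions $2 \leq |x| \leq 5$ the {\em collars} of $N_t$. In the next result, $t$ may be arbitrarily small compared with the perturbation of the sheets.

\begin{prop} \label{neckprop}
There are $\eta, t_0, C > 0$, depending only on the model, with the following property. Let $\Theta$ be a smooth closed $3$-form on $D$, and let $u^\pm$ be functions on the balls $\{ |x| \leq 5 \} \subset \Pi^\pm$, such that
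\begin{equation*}
\| \Theta - \Theta_c \|_{C^{10}} \leq \eta, \qquad
\| u^\pm \|_{C^{2,\gamma}} \leq \eta, \qquad
F_\Theta(u^\pm) = 0 \ \text{ for } |x| \leq 3.
\end{equation*}
For each $t \in (0, t_0]$ there are a $C^{1,\gamma}$ Lagrangian immersion $\iota : N_t \to D$ and $3$-forms $E^\pm$ on $\Pi^\pm$, supported in $3 \leq |x| \leq 4$, such that:
\begin{itemize}
\item[(a)] The collars are mapped to graphs $y = d\tilde u^\pm(x)$, where $\tilde u^\pm = u^\pm$ for $|x| \geq 4$ and $F_\Theta(\tilde u^\pm) = F_\Theta(u^\pm) + E^\pm$. Outside the collars, $\iota^* \Theta = 0$.
\item[(b)] $\| E^\pm \|_{C^{0,\gamma}} \leq C t^{5/2}$.
\item[(c)] The flux $\A = \A_\Theta(\iota(tS))$ satisfies
\begin{equation*}
\int_{\Pi^+} E^+ = -\A, \qquad \int_{\Pi^-} E^- = \A, \qquad
\tfrac12 \A_0 t^3 \leq \A \leq 2 \A_0 t^3.
\end{equation*}
\item[(d)] For fixed $\Theta$, the number $\A$ and the forms $E^\pm \in C^0$ depend continuously on $t$ and on $u^\pm$, where the latter carry the $C^2$ topology.
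\end{itemize}
\end{prop}

The proof uses two lemmas. The first straightens the sheets $\Sigma^\pm = \{ y = du^\pm(x) \}$, and the second is the linear estimate. Put $K = \{ |q| \leq \frac52, \ |p| \leq \frac52 \}$.

\begin{lemma} \label{straightlemma}
If $\eta$ is small, there is a symplectic embedding $\Psi : K \to D$ such that $\| \Psi - \mathrm{id} \|_{C^5} \leq C\eta$, the form $\Psi^* \Theta$ pulls back to zero on $\Pi^\pm \cap K$, and
\begin{equation} \label{translationeq}
\Psi(x,y) = (x, y + du^\pm(x)) \qquad \text{for } |x| \geq 2, \ |y| \leq \tfrac12.
\end{equation}
\end{lemma}
\begin{proof}
For $|x| \leq 3$ the functions $u^\pm$ solve the elliptic equation $F_\Theta(u^\pm) = 0$, and $F_{\Theta_c}(0) = 0$. Interior Schauder estimates give $\| u^\pm \|_{C^9} \leq C\eta$ on $|x| \leq \frac{11}{4}$.

Fix a smooth function $\chi$ on $\R^3$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $\frac32$. Let $\Psi^+$ be the time-one map of the Hamiltonian $\chi(p) u^+(q)$. We use the sign convention for which it translates $p$ by $du^+(q)$ when $p$ is small. It takes $\Pi^+$ to $\Sigma^+$, and it is the identity for $|p| \geq \frac32$. The Lagrangian $(\Psi^+)^{-1}(\Sigma^-)$ is close to $\Pi^-$, so it is a graph $y = d\hat u(x)$. We normalize by $\hat u(0) = 0$. Then $\| \hat u \|_{C^7} \leq C\eta$ on $|x| \leq \frac{11}{4}$, and $d\hat u = du^-$ for $|x| \geq \frac32$.

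Let $\Psi^-$ be the time-one map of $\chi(q) \hat u(p)$. It takes $\Pi^-$ to the graph of $d\hat u$, and it is the identity for $|q| \geq \frac32$. It preserves the Lagrangian $\Pi^+$, because its Hamiltonian vanishes there. Hence $\Psi = \Psi^+ \circ \Psi^-$ satisfies~\eqref{translationeq} and the $C^5$ estimate. It maps $\Pi^\pm \cap K$ into $\Sigma^\pm \cap \{ |x| \leq 3 \}$, where $\Theta$ pulls back to zero.
\end{proof}

We use~\eqref{translationeq} to extend $\Psi$ to the regions $2 \leq |x| \leq 5$, $|y| \leq \frac12$.

Around each point of $N_t$ take the ball in $N_t$ whose radius is a small fixed multiple of $\rho$, and dilate it by $1/\rho$. These {\em rescaled balls} have uniformly bounded geometry, including at $\partial N_t$. Let $\| w \|_{k,\beta}$ be the supremum, over all centres, of $\rho^{-\beta}$ times the $C^{k,\gamma}$ norm of $w$ on the rescaled ball.

\begin{lemma} \label{linearlemma}
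If $w$ vanishes on $\partial N_t$, then $\| w \|_{2,-1/2} \leq C \| \Delta w \|_{0,-5/2}$.
\end{lemma}
\begin{proof}
Take $\Delta = \operatorname{div} \nabla$. On a minimal $3$-fold in Euclidean space we have $\Delta \rho^2 = 6$ and $|\nabla \rho| \leq 1$. Therefore
\begin{equation*}
\Delta \rho^{-1/2} = -\tfrac12 \rho^{-5/2} \left( 3 - \tfrac52 |\nabla \rho|^2 \right) \leq -\tfrac14 \rho^{-5/2}.
\end{equation*}
The maximum principle gives $|w| \leq 4 \rho^{-1/2} \sup (\rho^{5/2} |\Delta w|)$. Now apply the Schauder estimates on the rescaled balls.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{neckprop}]
By the relative form of the Lagrangian neighbourhood theorem, a neighbourhood $\{ |\xi| < c\rho \}$ of the zero section of $T^*N$ maps symplectically to $\C^3$, by a map which extends the inclusion of $N$ and equals $(x, \xi) \mapsto (x, df^\pm(x) + \xi)$ for large $|x|$. Let $\Phi_t$ be the corresponding map for $tN$, and put $f_t^\pm(x) = t^2 f^\pm(x/t)$. Then $\nabla^k f_t^\pm = O(t^3 \rho^{-1-k})$.

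Let $\sigma$ be the $3$-form on $N_t$ which equals $F_\Theta(u^\pm)$ on the collars and is zero elsewhere. For $w$ vanishing on $\partial N_t$ define
\begin{equation*}
\iota_w = \Psi \circ \Phi_t \circ dw, \qquad G(w) = \iota_w^* \Theta - \sigma, \qquad G_c(w) = (\Phi_t \circ dw)^* \Theta_c.
\end{equation*}
We identify $3$-forms on $N_t$ with functions. Then $G_c(0) = 0$ and $DG_c(0) = \pm\Delta$. On the collars,
\begin{equation} \label{collareq}
G(w) = F_\Theta(u^\pm + f_t^\pm + w) - F_\Theta(u^\pm).
\end{equation}

{\em Step 1: the error.} We claim that
\begin{equation} \label{erroreq}
\| G(0) \|_{0,-5/2} \leq C \eta \, t^{5/2}.
\end{equation}
On $N_t \cap K$, the form $G(0)$ is the pullback of $\Psi^*\Theta - \Theta_c$. This difference is $O(\eta)$ in $C^4$, and pulls back to zero on both planes. So $G(0) = O(\eta)$ where $\rho \leq Ct$. On the graphical parts,
\begin{equation*}
|G(0)| \leq C\eta \left( |\nabla f_t^\pm| + |\nabla^2 f_t^\pm| \right) \leq C \eta \, t^3 \rho^{-3}.
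\end{equation*}
The same bounds hold in $C^{0,\gamma}$ on the rescaled balls. On the collars, \eqref{collareq} and $F_{\Theta_c}(f_t^\pm) = F_{\Theta_c}(0) = 0$ give
\begin{equation*}
G(0) = \int_0^1 \left( DF_\Theta(u^\pm + s f_t^\pm) - DF_{\Theta_c}(s f_t^\pm) \right) f_t^\pm \, ds,
\end{equation*}
which is $O(\eta t^3)$ in $C^{0,\gamma}$. Since $t^3 \rho^{-1/2} \leq t^{5/2}$, this proves~\eqref{erroreq}.

{\em Step 2: solving $G(w) = 0$.} Suppose that $\| w \|_{2,-1/2} \leq \kappa t^{5/2}$, with $\kappa$ small. On a rescaled ball the generating function of the deformation is $\rho^{-2} w$, whose $C^{2,\gamma}$ norm is at most $\kappa (t/\rho)^{5/2} \leq \kappa$. There $G$ and $G_c$ are pointwise functions of the first and second derivatives of $\rho^{-2}w$, and the function defining $G_c$ has uniformly bounded derivatives. So the coefficients of $DG_c(w) - DG_c(0)$ are $O(\kappa)$ in $C^{0,\gamma}$. The coefficients of $DG(w) - DG_c(w)$ are $O(\eta)$ in $C^{0,\gamma}$. This follows from Lemma~\ref{straightlemma} inside $K$, and from~\eqref{collareq} on the collars. Hence
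\begin{equation*}
\| (DG(w) - DG_c(0)) w' \|_{0,-5/2} \leq C (\eta + \kappa) \| w' \|_{2,-1/2}.
\end{equation*}
Fix $\kappa$ small, and then take $\eta$ much smaller than $\kappa$. By Lemma~\ref{linearlemma} and~\eqref{erroreq}, the map $w \mapsto w - DG_c(0)^{-1} G(w)$ is a contraction of the ball of radius $\kappa t^{5/2}$. Thus $G$ has a unique zero $w$ in this ball, and
\begin{equation} \label{weq}
\| w \|_{2,-1/2} \leq C \eta \, t^{5/2}.
\end{equation}

Fix a smooth function $\lambda(x)$, equal to $1$ for $|x| \leq 3$ and to $0$ for $|x| \geq 4$. On the collars put
\begin{equation*}
\tilde u^\pm = u^\pm + \lambda (f_t^\pm + w), \qquad E^\pm = F_\Theta(\tilde u^\pm) - F_\Theta(u^\pm).
\end{equation*}
Let $\iota$ be the graph of $d\tilde u^\pm$ on the collars, and $\iota_w$ elsewhere. By~\eqref{collareq}, $E^\pm$ vanishes for $2 \leq |x| \leq 3$. It also vanishes for $|x| \geq 4$, so we may extend it by zero. Now (a) holds, and (b) follows from~\eqref{weq}.

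{\em Step 3: the flux.} Let $N_t^\pm$ be the two halves of $N_t$, and let $B$ be a chain with $\partial B = \iota(tS)$. By (a),
\begin{equation*}
\int_{N_t^\pm} \iota^* \Theta = \int_{\Sigma^\pm} \Theta + \int_{\Pi^\pm} E^\pm.
\end{equation*}
The chain $\iota(N_t^\pm) \pm B - \Sigma^\pm$ is a cycle in $D$, so $\Theta$ integrates to zero over it. This gives the two identities in (c).

Translate $\iota(tS)$ by $-\Psi(0)$ and dilate it by $1/t$. By~\eqref{weq} and Lemma~\ref{straightlemma}, the result is within $C\eta$ of $S$ in $C^1$. Taking for $B$ the cone with vertex $\Psi(0)$, we find that $\A = t^3 (\A_0 + O(\eta))$. For small $\eta$, Lemma~\ref{modelfluxlemma} gives the inequalities in (c).

{\em Step 4: continuity.} Let $t_k \to t > 0$ and $u_k^\pm \to u^\pm$ in $C^2$, with all these data satisfying the hypotheses. By the interior estimates, the maps $\Psi_k$ converge to $\Psi$ in $C^2(K)$. Identify $N_{t_k}$ with $N_t$ by diffeomorphisms tending smoothly to the identity. By~\eqref{weq}, any subsequence of the $w_k$ has a further subsequence converging in $C^2$ to a zero of $G$ in the ball of Step 2. By uniqueness $w_k \to w$ in $C^2$, and (d) follows.
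\end{proof}

\section{Uniform gluing along trees} \label{gluingsec}

\subsection{Stable trees}

Fix a compact Calabi-Yau threefold $(X, J_0, \omega, \Omega_0)$.

\begin{defn} \label{configdefn}
A {\em configuration} is a finite quiver $Q$ without oriented cycles, together with the following data.
\begin{itemize}
\item For each vertex $i$, a closed, connected, embedded special Lagrangian $L_i$ of phase $0$. These are pairwise distinct.
\item For each arrow $a : i \to j$, a point $x_a$ of type one from $L_i$ to $L_j$. Distinct arrows with a common vertex have distinct points.
\end{itemize}
No condition is imposed on the other intersections of the $L_i$.

A {\em tree over $Q$} is a finite directed tree $T$, with at least one edge, and a map of quivers $T \to Q$ which is injective on the set of edges at each vertex. We write $L_v$ for the special Lagrangian that labels a vertex $v$ of $T$, and $d_i(T)$ for the number of vertices over $i$.
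\end{defn}

Let $(J, \omega, \Omega)$ be a nearby Calabi-Yau structure, and put
\begin{equation*}
\delta = \| \Omega - \Omega_0 \|_{C^{10}}, \qquad
\theta_T = \arg \sum_{v \in T} Z(L_v), \qquad
m_v = \im \left( e^{-i\theta_T} Z(L_v) \right),
\end{equation*}
where $Z$ denotes the periods of $\Omega$. Since $\sum m_v = 0$ and $T$ is a tree, there are unique numbers $A_e$, indexed by the edges, such that
\begin{equation} \label{balanceeq}
m_v = \sum_{e \text{ leaving } v} A_e - \sum_{e \text{ entering } v} A_e
\qquad \text{for every vertex } v.
\end{equation}

\begin{defn}
The tree $T$ is {\em stable} for $\Omega$ if $A_e > 0$ for every edge $e$.
\end{defn}

This is the balancing condition of Joyce~\cite[\S 9]{JV}. Stable trees also occur as torus fixed points in moduli spaces of quiver representations, where Weist~\cite{W} used them to prove exponential lower bounds for Euler characteristics.

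\begin{lemma} \label{boundlemma}
For small $\delta$, every stable tree satisfies $|\theta_T| \leq C\delta$, $|m_v| \leq C\delta$ and $A_e \leq C\delta$.
\end{lemma}
\begin{proof}
The numbers $Z(L_i)$ lie in a convex sector $|\arg z| \leq C\delta$, and hence so do their sums. This bounds $\theta_T$, and then $m_v$. Number the vertices of $Q$ so that every arrow increases the number. Let $M_k$ be the largest value of $A_e$ among edges whose tail lies over one of the first $k$ vertices, with $M_k = 0$ if there are none. Let $n$ be the number of arrows of $Q$. At most $n$ edges enter any vertex of $T$. So~\eqref{balanceeq} and positivity give $M_k \leq C\delta + n M_{k-1}$. As $Q$ is finite, the bound follows.
\end{proof}

\subsection{The gluing theorem}

\begin{thm} \label{gluingthm}
For each configuration $Q$ there is $\delta_0 > 0$ with the following property. Let $(J, \omega, \Omega)$ be a Calabi-Yau structure with $\| \Omega - \Omega_0 \|_{C^{10}} \leq \delta_0$.
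\begin{itemize}
\item[(i)] For every stable tree $T$ over $Q$, there is a special Lagrangian immersion $\iota_T : L_T \to X$ of phase $\theta_T$ in the homology class $\sum_v [L_v]$. Here $L_T$ is the connected sum of the $L_v$ along the edges of $T$.
\item[(ii)] Suppose that $\gcd_i d_i(T) = \gcd_i d_i(T') = 1$. If $\iota_T$ and $\iota_{T'}$ have the same image, then $T$ and $T'$ are isomorphic over $Q$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of (i)]
We first make the choices which depend only on $Q$. Take disjoint geodesic balls around the distinct points among the $x_a$. We make them so small that each $L_i$ meets each ball either not at all, or in one disc transverse to its boundary. Inside these balls choose, for every arrow $a : i \to j$, a Darboux chart centred at $x_a$ in which $L_i = \Pi^+$, $L_j = \Pi^-$, and $\Omega_0 = \Omega_c$ at the origin. Choose Lagrangian neighbourhoods of the $L_i$ which agree, near the point of each arrow at $i$, with the coordinates $(x,y)$ of its chart.

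Let $\eta$ and $t_0$ be valid in Proposition~\ref{neckprop} for all the arrows. Multiply the metric by a large constant and dilate the charts. We may then assume that each chart contains $D$, that the charts and the Lagrangian neighbourhoods agree on $D$, and that $\| \im \Omega_0 - \Theta_c \|_{C^{10}(D)} \leq \eta/2$. This changes $\delta$ only by a bounded factor. Finally, fix $\epsilon_1 > 0$ so small that Lemma~\ref{sheetlemma} applies on each $L_i$ whenever $\epsilon \leq 2\epsilon_1$, and gives solutions whose $C^{2,\gamma}$ norm in the charts is at most $\eta$.

Now let $T$ be stable, and put $\Theta = \im(e^{-i\theta_T} \Omega)$. By Lemma~\ref{boundlemma}, $\Theta$ is within $C\delta$ of $\im \Omega_0$ in $C^{10}$. For small $\delta$ this distance is at most $\epsilon_1$, and $\Theta$ is within $\eta$ of $\Theta_c$ in each chart. Note that $\int_{L_v} \Theta = m_v$. Each edge $e$ at a vertex $v$ determines an annulus $\{ 3 \leq |x| \leq 4 \}$ in $L_v$. For different edges at $v$ these lie in disjoint charts.

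Let $\mathcal K$ be the set of tuples $(\sigma_v, t_e)$, indexed by the vertices and edges of $T$, such that $\sigma_v$ is a $3$-form on $L_v$ supported in these annuli, and
\begin{equation*}
\| \sigma_v \|_{C^{0,\gamma}} \leq \epsilon_1, \qquad
\int_{L_v} \sigma_v = m_v, \qquad
\frac{A_e}{2\A_{0,e}} \leq t_e^3 \leq \frac{2A_e}{\A_{0,e}}.
\end{equation*}
Here $\A_{0,e}$ is the flux of the model neck for $e$. For small $\delta$, Lemma~\ref{boundlemma} shows that $\mathcal K$ is not empty and that $0 < t_e \leq C\delta^{1/3} \leq t_0$. The set $\mathcal K$ is convex, and it is compact when the $\sigma_v$ carry the $C^0$ topology.

Given a point of $\mathcal K$, let $u_v$ be the solution of $F_\Theta(u_v) = \sigma_v$ from Lemma~\ref{sheetlemma}. For an edge $e : v \to v'$ we can apply Proposition~\ref{neckprop} with $u^+ = u_v$, $u^- = u_{v'}$ and $t = t_e$. We obtain a neck with flux $\A_e$, and forms $E_{e,v} = E^+$ and $E_{e,v'} = E^-$. Define
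\begin{equation} \label{mapeq}
\hat\sigma_v = -\sum_{e \text{ at } v} \frac{A_e}{\A_e} E_{e,v},
\qquad
\hat t_e = t_e \left( \frac{A_e}{\A_e} \right)^{1/3}.
\end{equation}

We check that this tuple lies in $\mathcal K$. The inequalities in part (c) of the proposition show that $\hat t_e$ lies in the required interval, and that $A_e/\A_e \leq 4$. The identities in (c), together with~\eqref{balanceeq}, give
\begin{equation*}
\int_{L_v} \hat\sigma_v = \sum_{e \text{ leaving } v} A_e - \sum_{e \text{ entering } v} A_e = m_v.
\end{equation*}
The number of edges at $v$ is bounded in terms of $Q$. So (b) gives $\| \hat\sigma_v \|_{C^{0,\gamma}} \leq C\delta^{5/6}$, which is at most $\epsilon_1$ for small $\delta$. None of the restrictions placed on $\delta$ involves $T$.

The map~\eqref{mapeq} is continuous by Lemma~\ref{sheetlemma} and (d). By Schauder's theorem it has a fixed point. There $\A_e = A_e$ for all $e$, and hence
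\begin{equation} \label{fixedeq}
F_\Theta(u_v) + \sum_{e \text{ at } v} E_{e,v} = 0.
\end{equation}

Take the disjoint union of the graphs of the $du_v$. For each edge, remove the two discs $|x| \leq 5$ and insert the corresponding neck. By (a) this defines a $C^{1,\gamma}$ Lagrangian immersion $\iota_T$ of $L_T$. By (a) and~\eqref{fixedeq} we have $\iota_T^* \Theta = 0$. So it is special Lagrangian, and smooth after reparametrization. Each surgery takes place in a ball and respects the orientations, so the homology class is $\sum_v [L_v]$.
\end{proof}

\begin{proof}[Proof of (ii)]
At the fixed point we have $\| u_v \|_{C^{2,\gamma}} \leq C\delta^{5/6}$. So by decreasing $\delta_0$ we can make all the graphs as close as we like to the $L_i$ in $C^1$.

Let $\mathcal G$ be the space of germs of real analytic $3$-dimensional submanifolds contained in $\iota_T(L_T)$. Its basic open sets consist of the germs of one submanifold at all of its points. It is Hausdorff by the identity theorem. Locally $\iota_T(L_T)$ is a finite union of analytic branches, and each germ in $\mathcal G$ is one of them. Hence the natural map $L_T \to \mathcal G$ is a surjective local homeomorphism. As $L_T$ is compact and connected, it is a covering of some finite degree $d$.

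Distinct $L_i$ meet in nowhere dense sets. So we can fix a small disc in a cotangent fibre of $L_i$ which avoids the other $L_j$ and the geodesic balls. Its preimage under $\iota_T$ consists of exactly $d_i(T)$ points. Thus $d$ divides every $d_i(T)$, and $d = 1$. The same holds for $T'$. Since $\mathcal G$ depends only on the image, $\iota_T$ and $\iota_{T'}$ differ by a diffeomorphism $L_T \to L_{T'}$.

It remains to recover $T$ from $\iota_T$. The components of the preimage of the geodesic balls are discs and copies of $S^2 \times [0,1]$. The latter correspond to the edges, and the components of their complement correspond to the vertices. The label of a vertex is the $L_i$ whose transverse disc it meets. The label of an edge is determined by those of its ends and by the ball in which it lies.
\end{proof}

\begin{rmk}
We never invert the Laplacian of $L_T$, whose first positive eigenvalue has no uniform lower bound. The only obstruction to solving on a summand is an integral, and the flux identity computes that integral exactly. The combination of balancing formulas with Schauder's theorem is familiar from the work of Kapouleas~\cite{Ka} on surfaces of constant mean curvature.
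\end{rmk}

\section{Special Lagrangian homology spheres} \label{examplessec}

We now apply Theorem~\ref{gluingthm} to configurations of real loci. Each threefold below is simply connected and carries the Ricci-flat metric in the class $c_1(\mathcal O(1))$, which has holonomy $\mathrm{SU}(3)$. By uniqueness, this metric is preserved by the linear automorphisms, and by complex conjugation when the equation is real. In the latter case the real locus is special Lagrangian, of phase $0$ for a real holomorphic volume form.

Our stable trees come from the following construction, which is the northwest corner rule for transportation problems.

\begin{lemma} \label{intervallemma}
Divide an interval in two ways, into subintervals called {\em sources} and subintervals called {\em sinks}, with no interior division point in common. Draw an edge from a source to a sink whenever they overlap. The resulting graph is a tree. If $m_v$ is the length of $v$ for a source, and minus the length for a sink, then the solution of~\eqref{balanceeq} is positive.
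\end{lemma}
\begin{proof}
With $k$ sources and $l$ sinks there are $k + l - 1$ overlaps. Consecutive overlaps share a vertex, so the graph is connected, and hence it is a tree. The lengths of the overlaps solve~\eqref{balanceeq}.
\end{proof}

\subsection{Spheres in double octics}

A {\em double octic} is a smooth threefold $X_f = \{ w^2 = f(x_0, x_1, x_2, x_3) \}$ in $\mathbb P(4,1,1,1,1)$, where $f$ is a form of degree $8$. In the chart $x_0 = 1$ its holomorphic volume form is $\Omega_f = dx_1 \wedge dx_2 \wedge dx_3 / w$. By the description of the Hodge filtration in terms of residues~\cite{St}, the class $[\Omega_f]$ and its first derivatives with respect to $f$ span $H^{3,0} \oplus H^{2,1}$. In particular, an open set of octics gives an open set in the complex moduli space.

\begin{thm} \label{octicthm}
There is a non-empty open set $\mathcal U$ of octic forms such that, for every $f \in \mathcal U$, the following hold in $X_f$ with its Ricci-flat metric.
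\begin{itemize}
\item[(i)] The phases of the immersed special Lagrangian $3$-spheres are dense in some interval. In particular, such spheres occur in infinitely many pairwise non-proportional homology classes.
\item[(ii)] There is $c > 0$ such that, for all large $V$, there are at least $e^{cV}$ immersed special Lagrangian $3$-spheres of volume at most $V$, with pairwise distinct images. They can be taken in a single homology class, depending on $V$.
\end{itemize}
\end{thm}

We first describe the configuration. Let $f_0 = x_0^8 - x_1^8 - x_2^8 - x_3^8$. The real locus of $X_{f_0}$ lies in the chart $x_0 = 1$, where it is the sphere
\begin{equation*}
L_0 = \{ (w, x_1, x_2, x_3) \in \R^4 : w^2 + x_1^8 + x_2^8 + x_3^8 = 1 \}.
\end{equation*}
Let $h$ be the cyclic permutation of $x_1, x_2, x_3$ which takes the first axis to the second. With $\zeta = e^{i\pi/8}$, put
\begin{equation*}
g(w, x_0, x_1, x_2, x_3) = (-iw, x_1, x_0, \zeta x_2, \zeta^3 x_3).
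\end{equation*}
The map $g$ changes the sign of $w^2 - f_0$. In the chart it multiplies both $w$ and $dx_1 \wedge dx_2 \wedge dx_3$ by $-i x_1^{-4}$. So $g$ and $h$ are automorphisms which preserve $\Omega_{f_0}$. Therefore
\begin{equation*}
L_1 = g L_0, \qquad L_2 = h L_1, \qquad L_3 = h^2 L_1
\end{equation*}
are special Lagrangian spheres of phase $0$, with the same volume as $L_0$.

\begin{lemma} \label{meetlemma}
For $j = 1, 2, 3$, the intersection $L_0 \cap L_j$ consists of the two points $x_j = \pm 1$ on the $x_j$-axis. Both are of type one from $L_0$ to $L_j$.
\end{lemma}
\begin{proof}
As $h$ preserves $L_0$, we may take $j = 1$. In the chart, $L_1$ is given by $w \in i\R$, $x_1 \in \R$, $x_2 \in \zeta\R$ and $x_3 \in \zeta^3\R$. So it meets $L_0$ exactly where $w = x_2 = x_3 = 0$ and $x_1 = \pm 1$. At these points $(w, x_2, x_3)$ are holomorphic coordinates. Their axes are orthogonal, since changing the sign of any one of them is an isometry. The tangent planes are $\R^3$ and $i\R \oplus \zeta\R \oplus \zeta^3\R$. The angles are $\frac{\pi}{2}$, $\frac{\pi}{8}$ and $\frac{3\pi}{8}$, whose sum is $\pi$.
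\end{proof}

We thus have a configuration $Q$ with three vertices and four arrows:
\begin{equation*}
L_1 \ \leftleftarrows \ L_0 \ \rightrightarrows \ L_2.
\end{equation*}
Fix a small $h$-invariant open ball of octics around $f_0$ on which Theorem~\ref{gluingthm} applies. On it the periods $Z_j = \int_{L_j} \Omega_f$ are holomorphic functions of $f$, with small arguments. Wherever $\arg Z_0 \neq \arg(Z_1 + Z_2)$, there are unique real numbers $\alpha$ and $\beta$ with
\begin{equation} \label{abeq}
Z_1 = \alpha (Z_1 + Z_2) - \beta Z_0.
\end{equation}
Let $\mathcal U$ be the open subset of the ball on which
\begin{equation} \label{Ueq}
\arg Z_0 > \arg(Z_1 + Z_2), \qquad |\alpha - \tfrac12| < \tfrac{1}{20}, \qquad |\beta| < \tfrac{1}{20}.
\end{equation}

\begin{lemma} \label{nonemptylemma}
The set $\mathcal U$ is not empty.
\end{lemma}
\begin{proof}
The class $\Gamma = 3[L_0] - [L_1] - [L_2] - [L_3]$ is invariant under $h$. It is non-zero, because $\Gamma \cdot [L_0] = \pm 6$ by Lemma~\ref{meetlemma}. The function $f \mapsto \int_\Gamma \Omega_f$ vanishes at $f_0$. If its differential vanished there too, the real class $\Gamma$ would annihilate $H^{3,0} \oplus H^{2,1}$ and its conjugate, which is impossible. The function is $h$-invariant, so its differential is non-zero on the subspace of $h$-invariant octics.

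On that subspace $Z_1 = Z_2 = Z_3$, and hence $Z_0/Z_1$ is a non-constant holomorphic function with value $1$ at $f_0$. It therefore has positive argument at some points arbitrarily near $f_0$. At such points $\alpha = \frac12$ and $\beta = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{octicthm}]
Fix $f \in \mathcal U$. Call a pair of integers $(k,r)$ {\em admissible} if
\begin{equation*}
r \text{ is prime}, \qquad \tfrac43 r \leq k \leq \tfrac53 r, \qquad \alpha k + \beta r \notin \Z.
\end{equation*}
Then $k$ and $r$ are coprime. As $\alpha \notin \Z$, the last condition cannot fail for two consecutive values of $k$. So every large prime occurs in an admissible pair, and the ratios $k/r$ are dense in $[\frac43, \frac53]$.

Given an admissible pair, put $b_1 = \alpha k + \beta r$ and $b_2 = k - b_1$. By~\eqref{Ueq}, both numbers lie between $\frac{11}{20} r$ and $\frac{29}{30} r$. Divide $[0, kr]$ into $k$ sources of length $r$, labelled $L_0$. Divide it also into $2r$ sinks of lengths $b_1, b_2, b_1, b_2, \ldots$, labelled alternately $L_1$ and $L_2$. The division points of the second partition are either multiples of $k$ or non-integers. So no interior division point is shared, and Lemma~\ref{intervallemma} gives a tree $T$.

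{\em Stability.} Let $\theta = \arg(kZ_0 + r(Z_1 + Z_2))$ and $m_j = \im(e^{-i\theta} Z_j)$. By~\eqref{Ueq} we have $m_0 = \kappa r$ for some $\kappa > 0$. From $k m_0 + r(m_1 + m_2) = 0$ we get $m_1 + m_2 = -\kappa k$. Then~\eqref{abeq} gives $m_1 = -\kappa b_1$ and $m_2 = -\kappa b_2$. By Lemma~\ref{intervallemma}, all the $A_e$ are positive.

{\em Labelling the edges.} The sinks are shorter than the sources, while two consecutive sinks have total length $k > r$. So each sink has degree $1$ or $2$, and each source has degree $2$ or $3$. There are $k + 2r - 1$ edges, and hence $2r - 1 - k$ sources of degree $3$.

For $j = 1, 2$, let $T_j$ be the subgraph formed by the edges which end at sinks labelled $L_j$. Since these labels alternate, $T_j$ has no vertex of degree $3$, and is a disjoint union of paths. A source joins two sinks with the same label exactly when it has degree $3$ in $T$. The total number of paths in $T_1$ and $T_2$ is therefore
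\begin{equation*}
2r - (2r - 1 - k) = k + 1.
\end{equation*}
To make $T$ a tree over $Q$, we assign the two arrows from $L_0$ to $L_j$ alternately along each path of $T_j$. This can be done in $2^{k+1}$ ways.

The tree $T$ consists of a path through all the sources, with at most one leaf attached to each source. So it has at most two automorphisms as a directed graph. We obtain at least $2^k$ pairwise non-isomorphic stable trees over $Q$.

{\em The spheres.} These trees have multiplicities $(k, r, r)$, which have no common factor. A connected sum of $3$-spheres along a tree is a $3$-sphere. So Theorem~\ref{gluingthm} gives at least $2^k$ immersed special Lagrangian spheres in $X_f$, with distinct images, in the class $k[L_0] + r[L_1] + r[L_2]$.

Their phase is $\arg(\frac{k}{r} Z_0 + Z_1 + Z_2)$. This is a continuous, strictly increasing function of $k/r$, which proves (i). Their volume is at most $Cr$. For large $V$, Bertrand's postulate gives a prime $r$ between $V/(2C)$ and $V/C$, which proves (ii).
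\end{proof}

\subsection{Rational homology spheres in quintics}

The real loci used next, and their intersections, were studied by Brunner, Douglas, Lawrence and R\"omelsberger~\cite{BDLR}.

\begin{thm} \label{quinticthm}
Let $s \in \C$ be non-zero and sufficiently small, and let
\begin{equation*}
X_s = \{ x_1^5 + x_2^5 + x_3^5 + x_4^5 + x_5^5 + s \, x_1^3 x_2^2 = 0 \} \subset \mathbb P^4.
\end{equation*}
For every $n \geq 1$ there are at least $3 \cdot 4^{n-1}$ special Lagrangian immersions into $X_s$ of the connected sum of $2n+1$ copies of $\RP^3$, with pairwise distinct images and volume at most $Cn$.
\end{thm}
\begin{proof}
Let $L \cong \RP^3$ be the real locus of $X_0$. Let $\mu = -e^{i\pi/5}$, which is a primitive fifth root of unity. Consider vectors $\nu \in (\Z/5)^5$ with $\sum \nu_j = 0$, taken modulo $(1,1,1,1,1)$. The automorphisms $g_\nu = \mathrm{diag}(\mu^{\nu_j})$ preserve the holomorphic volume form of $X_0$. So the $L_\nu = g_\nu L$ are distinct special Lagrangians of phase $0$. Put
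\begin{equation*}
\nu^{(3)} = (1,0,0,2,2), \qquad \nu^{(4)} = (1,0,2,0,2), \qquad \nu^{(5)} = (1,0,2,2,0).
\end{equation*}
For $j = 3, 4, 5$, let $p_j$ be the point with $x_2 = 1$, $x_j = -1$ and the other three coordinates zero. Those three are local coordinates at $p_j$. Their axes are orthogonal, since each can be multiplied separately by $\mu$. Thus $p_j$ is of type one from $L$ to $L_{\nu^{(j)}}$, with angles $\frac{\pi}{5}, \frac{2\pi}{5}, \frac{2\pi}{5}$. Consequently $g_\nu p_j$ is of type one from $L_\nu$ to $L_{\nu + \nu^{(j)}}$. We call this an arrow of {\em colour} $j$. It raises the {\em level} $\ell = \nu_1 - \nu_2 \in \Z/5$ by one.

In the chart $x_2 = 1$, write $u = x_1$ and $\Omega_s = du \wedge dx_3 \wedge dx_4 / x_5^4$. Let $\varpi(s)$ be the period of $\Omega_s$ over $[L]$. A change of variables by $g_\nu$ shows that the period over $[L_\nu]$ is $\varpi(\mu^{3\ell} s)$.

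We claim that $\varpi'(0) \neq 0$. For real $s$ we integrate $|\Omega_s|$ over the real locus of $X_s$. Scaling $x_3$ and $x_4$ gives
\begin{equation*}
\varpi(s) = \int_{\R^3} \frac{du \, dx_3 \, dx_4}{|u^5 + su^3 + 1 + x_3^5 + x_4^5|^{4/5}}
= c_0 \int_\R \frac{du}{|u^5 + su^3 + 1|^{2/5}},
\end{equation*}
with $0 < c_0 < \infty$. We differentiate at $s = 0$, taking the principal value at the simple root $u = -1$. Substituting $u \mapsto -u$ on $(-1,0)$ and $u \mapsto -1/u$ on $(-\infty,-1)$, we find
\begin{equation*}
\varpi'(0) = -\frac{2c_0}{5} \left( \int_0^\infty \frac{u^3 \, du}{(1 + u^5)^{7/5}} + \int_0^1 \frac{(u^2 - u^3) \, du}{(1 - u^5)^{7/5}} \right) < 0.
\end{equation*}

It follows that, for small $s \neq 0$, the five numbers $\arg \varpi(\mu^{3\ell} s)$ are not all equal. So for some $\ell \in \Z/5$ the argument at level $\ell$ exceeds the one at level $\ell + 1$. Let $Q$ consist of the $L_\nu$ of these two levels, with the coloured arrows from the first level to the second. Each vertex has one arrow of each colour, and their points are distinct. So $Q$ is a configuration. There are only five possibilities for $Q$, so Theorem~\ref{gluingthm} applies for all small $s$.

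Apply Lemma~\ref{intervallemma} to $n+1$ sources of length $n$ and $n$ sinks of length $n+1$. The resulting tree is a path with $2n$ edges. Fix the label of its first vertex, and colour the edges so that adjacent ones differ. This determines a tree over $Q$, in $3 \cdot 2^{2n-1}$ ways, and each isomorphism class occurs at most twice. The period of a vertex depends only on its level. So the $m_v$ are a positive multiple of the signed lengths, and these trees are stable. A common divisor of the multiplicities divides both $n$ and $n+1$. The result now follows from Theorem~\ref{gluingthm}.
\end{proof}

\section{Conclusion} \label{conclusionsec}

\subsection{Generalizations}

The proof of Theorem~\ref{gluingthm}(i) uses only a positive solution of~\eqref{balanceeq}, and not its uniqueness. It therefore applies, with the same $\delta_0$, to any finite connected graph over $Q$ equipped with such a solution. Each independent cycle of the graph then adds a summand $S^1 \times S^2$ to the special Lagrangian.

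\subsection{Questions for future study}

The sheets over a given $L_i$ are graphs of exact $1$-forms, and two of them meet wherever the difference of their potentials has a critical point. Our estimates do not control these points. This leads to the first of three questions.
\begin{itemize}
\item Can infinitely many of the spheres be chosen to be embedded?
\item Is the special Lagrangian associated to a stable tree unique, and what are the other contributions to the count proposed in~\cite{Jcount} in these homology classes?
\item Does every stable representation of $Q$ correspond to a special Lagrangian brane, in one neighbourhood of $\Omega_0$ that is independent of the dimension vector?
\end{itemize}

\end{document}
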